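\documentclass[12pt]{amsart}

\usepackage{amsfonts, amsmath, amssymb, amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{thm1}{Theorem 1}
\newtheorem*{thm2}{Theorem 2}

\def\rr{\mathbb{R}}
\def\cc{\mathbb{C}}
\def\hh{\mathbb{H}}
\def\dbar{\bar\partial}
\newcommand{\WP}{\mathrm{WP}}
\newcommand{\QS}{\mathrm{QS}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\title{Commutators in the Weil--Petersson class and related groups of circle homeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gardiner and Sullivan \cite{GS} introduced the group of symmetric homeomorphisms of the circle,
and Cui \cite{Cui} and Takhtajan and Teo \cite{TT} the group of Weil--Petersson homeomorphisms.
The latter is the case $p=2$ of the groups $\WP_p$, $1\le p<\infty$, defined by $p$-integrability of the complex dilatation.
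We decide which of these groups are simple.
The group of symmetric homeomorphisms is simple, and $\WP_p$ is simple if and only if $p>1$.
In the simple cases, every element is a product of sixteen conjugates of any given nontrivial element and its inverse.
The group $\WP_1$ has a nontrivial homomorphism to $\rr$. Its commutator subgroup is simple and lies in every nontrivial normal subgroup.
\end{abstract}

\maketitle

\section*{Introduction}

In \cite{GS} Gardiner and Sullivan singled out the subgroup $\Sym$ of symmetric homeomorphisms inside the group $\QS$ of quasisymmetric homeomorphisms of the circle.
A smaller subgroup is the Weil--Petersson class $\WP_2$ of \cite{Cui,TT}.
Shen \cite{Shen} proved that it consists of the absolutely continuous homeomorphisms $h$ with $\log h'\in H^{1/2}$, and that its elements need not be Lipschitz.
It is the group of weldings of the curves of finite Loewner energy \cite{Wang}, and it belongs to a family $\WP_p$, $1\le p<\infty$, studied in \cite{Guo,WM}.
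These groups have mostly been examined from the side of analysis. On the algebraic side, Fan \cite{Fan} has recently studied the normalizers of $\WP_2$ and of its point stabilizers.

A basic question about a large group of homeomorphisms is whether it is simple.
The group of orientation preserving $C^r$ diffeomorphisms of the circle is simple for $r\neq 2$, by work of Epstein, Mather and Thurston \cite{Eps,Mather,Thu}.
On the other hand, Mather \cite{Mather3} showed that the diffeomorphisms whose derivative has bounded variation do not form a perfect group.
Giblin \cite{Gib} proved simplicity of the orientation preserving quasiconformal group of $S^n$ for $n\ge 2$, using Anderson's infinite products of conjugate copies of one map \cite{And}.
That argument is not available in $\Sym$ or $\WP_p$: shrinking a map does not reduce its dilatation, so such a product leaves the group.
To our knowledge the question has remained open for $\Sym$ and for every $\WP_p$, including $\WP_2$.
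Our first theorem answers it in all cases but one.

\begin{thm1}
Let $G$ be one of the groups $\WP_p$ with $1<p<\infty$, $\Sym$, or $\QS$.
\begin{enumerate}
\item Every element of $G$ is a product of four commutators.
\item For any $g\neq 1$ in $G$, every element of $G$ is a product of sixteen conjugates of $g^{\pm1}$.
\item $G$ is simple.
\end{enumerate}
\end{thm1}

Anderson's method does apply to $\QS$, and we list this group only because our proof covers it.
The second theorem shows that the restriction on $p$ is sharp.

\begin{thm2}
The group $\WP_1$ has the following properties.
\begin{enumerate}
\item There is a nontrivial homomorphism $\WP_1\to\rr$.
\item Every nontrivial normal subgroup of $\WP_1$ contains the commutator subgroup $\WP_1'$.
\item $\WP_1'$ is simple.
\end{enumerate}
\end{thm2}

Both proofs use the commutator argument of Higman \cite{Hig} and Epstein \cite{Eps}, but they are otherwise quite different.
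Theorem 1 is proved in the hyperbolic plane. We cut a quasiconformal isotopy into dyadic pieces and place them along a binary tree of disjoint half-discs.
The idea of spreading the pieces of a subdivided isotopy over disjoint intervals comes from Tsuboi's work on $C^1$ diffeomorphisms \cite{Tsu}.
Theorem 2(1) is proved on the circle.
Like Mather \cite{Mather3}, we use the measure $d\log h'$. His homomorphism records its singular part and vanishes on $\WP_1$, so we need a different obstruction.
It is a transport estimate, similar in spirit to the arithmetic mean criterion for commutators in operator ideals \cite{DFWW}.

\section{Background}\label{sec:background}

Maps are composed from right to left, and $[a,b]=aba^{-1}b^{-1}$. All homeomorphisms preserve orientation.
We write $\hh$ for the upper half-plane, with coordinate $z=x+iy$, hyperbolic distance $d$, open hyperbolic discs $B(z,r)$, and area element $dA=y^{-2}dx\,dy$.
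The circle is $S=\rr\cup\{\infty\}$, and $\Delta_R=\{z\in\hh: |z|<R\}$.
A \emph{M\"obius map} is an element of $PSL_2(\rr)$. It is \emph{affine} if it fixes $\infty$.

We refer to \cite{AIM,Leh} for the standard theory of quasiconformal maps.
A quasiconformal self-map $F$ of $\hh$ has a complex dilatation $\mu_F=\dbar F/\partial F$.
It preserves null sets and extends by reflection to the sphere, so it has boundary values on $S$.
If $E$ and $F$ are $K$-quasiconformal, the chain rule gives
\begin{equation}\label{chain}
|\mu_{FE^{-1}}|\le C\,|\mu_F-\mu_E|\circ E^{-1},
\end{equation}
and the distortion theorem gives
\begin{equation}\label{qi}
d(F(z),F(z'))\le L\,d(z,z')+L.
\end{equation}
The constants $C$ and $L$ depend only on $K$.

The group $\QS$ consists of the boundary values of all such maps $F$.
We obtain $\Sym$ by requiring that $\mu_F$ vanish at infinity in $\hh$ \cite{GS}, and $\WP_p$ by requiring that $\mu_F\in L^p(dA)$.
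The space $L^p(dA)$ is not invariant under quasiconformal maps, so we shall replace it with a smaller one.

\begin{defn}
For a bounded measurable function $u$ on $\hh$, let $u^*(z)$ be the essential supremum of $|u|$ on $B(z,1)$.
For $1\le p<\infty$, let $X_p$ be the space of those $u$ with $u^*\in L^p(dA)$.
Let $X_0$ be the space of those $u$ such that each set $\{|u|>\varepsilon\}$ lies in a compact subset of $\hh$, up to a null set.
Let $X_\infty=L^\infty(\hh)$.
\end{defn}

From now on $X$ denotes one of these spaces. If $u\in X$ and $|v|\le |u|$, then $v\in X$.

\begin{lem}\label{spaces}
Let $u\in X$.
\begin{enumerate}
\item If $F$ is a quasiconformal self-map of $\hh$, then $u\circ F^{-1}\in X$.
\item For each $R$, the function $y^2\,1_{\Delta_R}$ lies in $X$.
\item Suppose that $X\neq X_1$. If $F_1,F_2,\ldots$ are $K$-quasiconformal self-maps of $\hh$ for a common $K$, then
$$
\sup_{j\ge1}\ \frac1j\,|u|\circ F_j^{-1}\in X .
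$$
\end{enumerate}
\end{lem}

\begin{proof}
All three statements are immediate for $X_0$ and $X_\infty$. For (3) in $X_0$, note that only finitely many of the terms exceed a given $\varepsilon$ anywhere. So let $X=X_p$ with $1\le p<\infty$.

Take a maximal $\frac12$-separated set $Z\subset\hh$, and let $m(\zeta)$ be the essential supremum of $|u|$ on $B(\zeta,\frac12)$ for $\zeta\in Z$.
The discs $B(\zeta,\frac14)$ are disjoint, and $u^*\ge m(\zeta)$ on $B(\zeta,\frac14)$. Hence $\sum m(\zeta)^p\le C\|u^*\|_p^p$.
The discs $B(\zeta,\frac12)$ cover $\hh$, so \eqref{qi} gives
$$
(u\circ F^{-1})^*\le\sup_{\zeta\in Z}\ m(\zeta)\,1_{B(F(\zeta),\,2L+1)} .
$$
Therefore $\|(u\circ F^{-1})^*\|_p\le C(K,p)\|u^*\|_p$, which proves (1).

If $v$ is the function in (3), the same estimate gives
$$
\|v^*\|_p^p\le\sum_j j^{-p}\,\|(u\circ F_j^{-1})^*\|_p^p\le C(K,p)^p\,\|u^*\|_p^p\sum_j j^{-p},
$$
and this is finite for $p>1$.

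Finally, $\log y$ and $\log|z|$ are $1$-Lipschitz for $d$. So $(y^21_{\Delta_R})^*\le e^2y^21_{\Delta_{eR}}$, which lies in $L^p(dA)$ for $p\ge1$.
\end{proof}

Let $Q=Q(X)$ be the set of quasiconformal self-maps $F$ of $\hh$ with $\mu_F\in X$.
By \eqref{chain} and Lemma \ref{spaces}(1) it is a group, and it contains the M\"obius maps.
Let $G=G(X)$ be its group of boundary values. Then $G(X_\infty)=\QS$ and $G(X_0)=\Sym$.

To identify $G(X_p)$ we use the following results.
Let $A_p$ be the Banach space of holomorphic functions $\phi$ on the lower half-plane with $y^2\phi(\bar z)\in L^p(dA)$, and let $T_p=PSL_2(\rr)\backslash \WP_p$.

\begin{thm}[Wei and Matsuzaki {\cite[Sections 2--4]{WM}}]\label{WMthm}
Let $1\le p<\infty$. Then $\WP_p$ is a group, and the Bers embedding identifies $T_p$ with a connected open subset of $A_p$.
Right translation by any element of $\WP_p$ is a homeomorphism of $T_p$.
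\end{thm}

\begin{thm}[Ahlfors and Weill, see {\cite[Theorem II.5.1]{Leh}}]\label{AW}
Let $\phi$ be holomorphic on the lower half-plane, and put $\nu(z)=-2y^2\phi(\bar z)$.
If $\|\nu\|_\infty<1$, then $\phi$ is the Bers image of the class with complex dilatation $\nu$.
\end{thm}

\begin{prop}\label{identify}
For $1\le p<\infty$ we have $G(X_p)=\WP_p$.
\end{prop}

\begin{proof}
Since $|u|\le u^*$ almost everywhere, $G(X_p)$ is a subgroup of $\WP_p$.
For $\phi\in A_p$ and $\nu$ as in Theorem \ref{AW}, subharmonicity of $|\phi|^p$ gives
$$
\nu^*(z)^p\le C\int_{B(z,2)}|\nu|^p\,dA .
$$
Hence $\nu\in X_p$, and $\|\nu\|_\infty<1$ if $\phi$ is small in $A_p$.
So the image of $G(X_p)$ in $T_p$ contains a neighbourhood of the base point.
By Theorem \ref{WMthm}, the image of every right coset of $G(X_p)$ is then open.
These images partition the connected space $T_p$, so there is only one coset.
\end{proof}

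\section{Commutators for $\Sym$ and for $\WP_p$ with $p>1$}\label{sec:simple}

Let $Q_c$ be the group of those elements of $Q$ that are the identity outside some $\Delta_R$, and let $G_c$ be its group of boundary values.
Both groups are normalized by the affine maps.
We first reduce the problem to $Q_c$. Everything before Proposition \ref{tree} holds for $X=X_1$ as well, and will be used again in Section \ref{sec:one}.

We need a cutoff function that is almost holomorphic along the real line.
Fix a smooth even function $c:\rr\to[0,1]$ which is $1$ on $[-1,1]$, is supported in $(-\sqrt2,\sqrt2)$, and is nonincreasing on $[0,\infty)$. Put
$$
\chi(z)=\Big(c(x)+iy\,c'(x)-\tfrac12y^2c''(x)\Big)\,c(y).
$$
Then $\chi=1$ for $|z|\le1$, $\chi=0$ for $|z|\ge2$, and $\chi(\bar z)=\overline{\chi(z)}$.
For $|y|\le 1$ we have $\dbar\chi=-\frac14y^2c'''(x)$. So $|\dbar\chi|\le Cy^2$ everywhere.

\begin{lem}\label{germs}
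\begin{enumerate}
\item Given an affine map $\sigma$ and $R>0$, some element of $Q_c$ agrees with $\sigma$ on $\Delta_R$.
\item Let $f$ be holomorphic near $x_0\in\rr$ and real on $\rr$, with $f'(x_0)>0$. Then some element of $Q_c$ agrees with $f$ near $x_0$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose that $\psi$ is holomorphic near $\{|z|\le 2r\}$ and real on $\rr$, and that $\chi(z/r)\psi(z)$ has Lipschitz constant at most $\frac12$.
Then $z+\chi(z/r)\psi(z)$ is a bi-Lipschitz homeomorphism of $\cc$ which preserves $\hh$.
Its dilatation is $O(y^2)$ and vanishes for $|z|\ge 2r$. By Lemma \ref{spaces}(2) it defines an element of $Q_c$.

For (1), write $\sigma=\sigma_1$ for a one-parameter group $\sigma_t$ of affine maps. Choose $r$ with $\sigma_t(\Delta_R)\subset\Delta_r$ for $0\le t\le1$.
Apply the construction to $\psi=\sigma_{1/n}-\id$ with $n$ large, and take the $n$th power of the result.

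For (2), part (1) lets us assume that $x_0=0$ and $f(z)=z+O(z^2)$.
Apply the construction to $\psi=f-\id$ with $r$ small.
\end{proof}

The next lemma is a compactly supported version of the classical path $t\mapsto t\mu$.

\begin{lem}\label{path}
Let $\mu\in X$ vanish outside $\Delta_1$, with $\|\mu\|_\infty<1$.
There are constants $R$ and $K$, a function $u\in X$, and $K$-quasiconformal maps $F_t\in Q_c$, $0\le t\le 1$, such that:
\begin{enumerate}
\item $F_0=\id$, and every $F_t$ is the identity outside $\Delta_{2R}$.
\item $\mu_{F_t}=t\mu$ on $\Delta_1$.
\item $|\mu_{F_t}-\mu_{F_s}|\le|t-s|\,u$ for all $s$ and $t$.
\item If $\mu=\mu_F$ for a quasiconformal map $F$ that is the identity outside $\Delta_1$, then $F_1=F$.
\end{enumerate}
\end{lem}

\begin{proof}
Extend $\mu$ to $\cc$ by $\mu(\bar z)=\overline{\mu(z)}$, and fix $k$ with $\|\mu\|_\infty<k<1$.
For complex $t$ with $|t|<1/k$, let $W_t$ be the quasiconformal map of $\cc$ with dilatation $t\mu$ and with $W_t(z)=z+O(1/z)$ at infinity.
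It depends holomorphically on $t$ \cite[Chapter 5]{AIM}. By uniqueness it commutes with complex conjugation when $t$ is real.

The map $W_t$ is univalent on $\{|z|>1\}$. For $|z|\ge2$, the area theorem gives $|W_t(z)-z|\le2/|z|$ and $|W_t'(z)-1|\le4/|z|^2$.
By Cauchy's estimate in the variable $t$, we obtain
\begin{equation}\label{lip}
|W_t(z)-W_s(z)|\le \frac{C|t-s|}{|z|},\qquad |W'_t(z)-W'_s(z)|\le \frac{C|t-s|}{|z|^2}
\end{equation}
for $s,t\in[0,1]$ and $|z|\ge 2$. For $R\ge4$ put
$$
F_t(z)=z+\chi(z/R)\,\big(W_t(z)-z\big).
$$
This map equals $W_t$ on $\{|z|\le R\}$ and is the identity on $\{|z|\ge2R\}$.
On $\{|z|\ge R/2\}$ the derivative of $F_t-\id$ is $O(R^{-2})$. We fix $R$ so that its norm is at most $\frac12$ there.
Then $F_t$ is a local homeomorphism of the sphere, and hence a homeomorphism.
It is quasiconformal, uniformly in $t$. It commutes with conjugation and is the identity near infinity, so it preserves $\hh$.

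On $\{|z|\le R\}$ the dilatation of $F_t$ is $t\mu$. On $\{R\le|z|\le 2R\}$ we have
$$
\dbar F_t=R^{-1}(\dbar\chi)(z/R)\,\big(W_t(z)-z\big),\qquad |\partial F_t|\ge\tfrac12,
$$
and $\partial F_t$ is Lipschitz in $t$ by \eqref{lip}.
So (3) holds with $u=|\mu|+Cy^21_{\Delta_{2R}}$, which lies in $X$.
Since $W_0=\id$, we get (1) and (2), and (3) with $s=0$ shows that $F_t\in Q_c$.
In the situation of (4), uniqueness gives $W_1=F$. So $W_1(z)=z$ for $|z|\ge 1$, and $F_1=F$.
\end{proof}

\begin{lem}\label{fragment}
Every element of $Q$ is a product of two M\"obius conjugates of elements of $Q_c$.
\end{lem}

\begin{proof}
Let $F\in Q$, and apply Lemma \ref{path} to $\mu=\mu_F1_{\Delta_1}$.
After reflection, $FF_1^{-1}$ is conformal on the image of the unit disc under $F_1$.
Choose $x_0\in(-1,1)$ with $F(x_0)\neq\infty$.
By Lemma \ref{germs}(2), some $E\in Q_c$ agrees with $FF_1^{-1}$ near $F_1(x_0)$.
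Then $EF_1\in Q_c$, and $(EF_1)^{-1}F$ is the identity near $x_0$.
A M\"obius map sending $x_0$ to $\infty$ conjugates the latter into $Q_c$.
\end{proof}

We recall Higman's argument \cite{Hig}, in the quantitative form used in \cite{BIP}.

\begin{lem}\label{higman}
Let $a,b\in G_c$, and let $g\in G$ be nontrivial. Then $[a,b]$ is a product of four conjugates of $g^{\pm1}$.
The conjugating elements lie in the group generated by $a$, $b$ and the M\"obius maps.
\end{lem}

\begin{proof}
Let $J$ be a compact interval containing the supports of $a$ and $b$.
Some arc is moved off itself by $g$, and a M\"obius map carries $J$ into that arc.
So, after conjugating $g$, we may assume that $g(J)\cap J=\emptyset$.
Then $ga^{-1}g^{-1}$ commutes with $a$ and $b$, and hence $[a,b]=[[a,g],b]$.
The element $[a,g]$ is a product of two conjugates of $g^{\pm1}$, so $[[a,g],b]$ is a product of four.
\end{proof}

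We come to the main construction.

\begin{prop}\label{tree}
If $X\neq X_1$, then every element of $Q_c$ is a product of two commutators of elements of $Q_c$.
\end{prop}

\begin{proof}
Let $F\in Q_c$. After conjugating by a dilation, $F$ is the identity outside $\Delta_1$.
Lemma \ref{path} then gives a path $F_t$ from $\id$ to $F$.
We conjugate the whole path by a further dilation, so that every $F_t$ is the identity outside $D=\Delta_{1/8}$.
Property (3) of that lemma persists, with a new function $u\in X$.

Step 1: We subdivide the path.
To each finite binary word $w$ assign a dyadic interval $I_w$. The empty word receives $[0,1]$, and $I_{w0}$ and $I_{w1}$ are the left and right halves of $I_w$.
If $I_w=[s,t]$, put $\Phi_w=F_tF_s^{-1}$. Then
$$
\Phi_\emptyset=F,\qquad \Phi_w=\Phi_{w1}\Phi_{w0}.
$$
Each $\Phi_w$ is $K^2$-quasiconformal and is the identity outside $D$. By \eqref{chain},
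\begin{equation}\label{piece}
|\mu_{\Phi_w}|\le C\,2^{-|w|}\;u\circ F_s^{-1}.
\end{equation}

Step 2: We place the pieces. Let
$$
\sigma_0(z)=\frac{z-2}4,\qquad \sigma_1(z)=\frac{z+2}4 .
$$
The sets $D$, $\sigma_0(\Delta_1)$ and $\sigma_1(\Delta_1)$ are disjoint subsets of $\Delta_1$.
Define $\tau_\emptyset=\id$ and $\tau_{wi}=\sigma_i\tau_w$, and let $D_w=\tau_w(D)$.
By induction on length, the half-discs $D_w$ are pairwise disjoint.
They form a locally finite family in $\hh$, because the radius of $D_w$ is $4^{-|w|}/8$.

We define three maps $A$, $A_0$ and $A_1$. They are the identity outside $\bigcup D_w$, and on $D_w$ they are given by
$$
A=\tau_w\Phi_w\tau_w^{-1},\qquad A_0=\tau_w\Phi_{w0}\tau_w^{-1},\qquad A_1=\tau_w\Phi_{w1}\tau_w^{-1}.
$$
By local finiteness, they are $K^2$-quasiconformal homeomorphisms of $\hh$.

Step 3: We check that these maps lie in $Q_c$.
List the binary words in order of length. The $j$th word $w$ satisfies $j<2^{|w|+1}$.
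By \eqref{piece}, on the corresponding half-disc $D_w$ we have
$$
|\mu_A|\le\frac{2C}{j}\;u\circ(\tau_wF_s)^{-1}.
$$
The maps $\tau_wF_s$ are all $K$-quasiconformal, so $\mu_A\in X$ by Lemma \ref{spaces}(3).
The same argument applies to $A_0$ and $A_1$, with $s$ the left endpoint of $I_{w0}$ and $I_{w1}$ respectively.

Step 4: We compute $A$ in two ways.
The relations $\Phi_w=\Phi_{w1}\Phi_{w0}$ give $A=A_1A_0$.
On the other hand, $\sigma_iA_i\sigma_i^{-1}$ acts on each $D_{wi}$ as $\tau_{wi}\Phi_{wi}\tau_{wi}^{-1}$, and is the identity elsewhere.
Since $A=F$ on $D$, we get
$$
A=(\sigma_1A_1\sigma_1^{-1})\,F\,(\sigma_0A_0\sigma_0^{-1}).
$$
Comparing the two expressions gives
$$
F=[\sigma_1,A_1^{-1}]\,[A_0,\sigma_0].
$$
The maps $A_i$ are the identity outside $\Delta_1$. So this formula remains true when each $\sigma_i$ is replaced with an element of $Q_c$ that agrees with it on $\Delta_1$.
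Such elements exist by Lemma \ref{germs}(1).
\end{proof}

\begin{proof}[Proof of Theorem 1]
By Proposition \ref{identify} and the discussion before it, $G=G(X)$ with $X\neq X_1$.
By Lemma \ref{fragment} and Proposition \ref{tree}, every element of $G$ is a product of four conjugates of commutators $[a,b]$ with $a,b\in G_c$.
This proves (1). Lemma \ref{higman} now gives (2), and (3) follows from (2).
\end{proof}

Taking $g$ to be a M\"obius map of order two, we obtain the following.

\begin{cor}
Every Weil--Petersson homeomorphism is a product of sixteen Weil--Petersson involutions.
\end{cor}

Lemma \ref{fragment} and Proposition \ref{tree} are statements about $Q$, so they also apply before passing to the boundary.

\begin{cor}
In the group of asymptotically conformal quasiconformal self-maps of $\hh$, every element is a product of four commutators.
\end{cor}

\section{Commutators for $\WP_1$}\label{sec:one}

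In this section $X=X_1$ and $G=\WP_1$.
We begin with the two parts of Theorem 2 that follow from the lemmas above.

\begin{prop}\label{monolith}
Every nontrivial normal subgroup of $G$ contains $G'$, and $G'$ is simple.
\end{prop}

\begin{proof}
Let $N$ be a nontrivial normal subgroup of $G$. By Lemma \ref{higman}, the image of $G_c$ in $G/N$ is abelian.
Fix $a\in G_c$. By Lemma \ref{germs}(1), conjugating $a$ by an affine map has the same effect as conjugating it by some element of $G_c$.
So every affine map commutes with $a$ modulo $N$.

If $m$ is a M\"obius map close to the identity, then $m^{-1}am$ also lies in $G_c$.
Hence the stabilizer of $m(\infty)$ in $PSL_2(\rr)$ commutes with $a$ modulo $N$ as well.
The stabilizers of two distinct points generate $PSL_2(\rr)$, so every M\"obius map commutes with $a$ modulo $N$.
By Lemma \ref{fragment}, $G/N$ is equal to the image of $G_c$. Thus $G'\subseteq N$.
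Taking $N=G'$, we also see that $G=G'G_c$.

Put $H=G_c\cap G'$. A nontrivial element of $G_c$ moves some interval off itself, so it does not commute with an affine conjugate of itself supported in that interval.
Applying this observation first in $G_c$ and then in $H$ shows that $H'\neq1$.

Now let $N$ be a nontrivial normal subgroup of $G'$.
The M\"obius group is perfect and so lies in $G'$. Hence $H'\subseteq N$ by Lemma \ref{higman}.
So $N$ contains the normal closure of $H'$ in $G'$.
That normal closure is normalized by $G_c$, and therefore by $G=G'G_c$.
By the first part it contains $G'$, and so $N=G'$.
\end{proof}

It remains to find a nontrivial homomorphism.
We give $S$ a smooth metric for which $x$ is arclength on $[-3,3]$, and we use this metric to measure lengths and derivatives on $S$.
The following regularity statement is essentially known; differentiability is due to Alberge and Brakalova \cite{AB}. We include a proof.

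\begin{lem}\label{regular}
Every $h\in\WP_1$ is a $C^1$ diffeomorphism, and $\log h'$ is absolutely continuous.
\end{lem}

\begin{proof}
The statement does not depend on the choice of smooth metric, so we work on the unit circle.
Write $h=g^{-1}f$, where $f$ and $g$ map the inside and the outside of the circle conformally onto the two sides of a quasicircle, with $f(0)=0$ and $g(\infty)=\infty$.
Up to reflection, the Schwarzian derivatives of $f$ and $g$ are the Bers images of $h$ and $h^{-1}$.
By Theorem \ref{WMthm} with $p=1$, the Schwarzian $S_f$ is integrable over the unit disc for Euclidean area.

Since $h\in\WP_2$ and $f$ is bounded, the function $n=f''/f'$ is square integrable over the disc (\cite{Cui,TT}, see also \cite[Section 2]{Shen}).
Hence $n'=S_f+\frac12n^2$ is integrable.
Integrating along radii shows that $n$ lies in the Hardy space $H^1$.
Its primitive $\log f'$ is therefore continuous on the closed disc and absolutely continuous on the circle \cite[Theorem 3.11]{Dur}.

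The same argument applies to $1/g(1/z)$.
So $f$ and $g$ are regular $C^1$ parametrizations of the same curve, and $h$ is a $C^1$ diffeomorphism.
Finally, $\log|h'|=\log|f'|-\log|g'|\circ h$ is absolutely continuous.
\end{proof}

Let $\mathcal M$ be the space of finite signed Borel measures on $S$. For $g\in G$ and $\lambda\in\mathcal M$, put $g^*\lambda=(g^{-1})_*\lambda$.
Let $\mathcal N$ be the linear span of all the measures $g^*\lambda-\lambda$.
By Lemma \ref{regular}, each $h\in G$ defines a measure $\nu_h=d\log h'$ in $\mathcal M$.
The chain rule gives $\nu_{gh}=h^*\nu_g+\nu_h$, so
\begin{equation}\label{hom}
G\longrightarrow\mathcal M/\mathcal N,\qquad h\longmapsto\nu_h+\mathcal N
\end{equation}
is a homomorphism. We now build an element outside its kernel.

\begin{defn}\label{special}
Let $0<\varepsilon\le1$ be a small constant, to be fixed in Lemma \ref{member}.
Choose inductively numbers $b_j>0$ and positive integers $\ell_j$, for $j\ge1$, such that
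$$
\sum_jb_j\le\varepsilon,\qquad \ell_jb_j\ge j,\qquad \ell_j\sum_{i>j}b_i\le1 .
$$
Put $\Lambda_j=j^{\ell_j}$.
Divide the positive integers into consecutive blocks $J_1,J_2,\ldots$, where $J_j$ has $10\Lambda_j$ elements.
Set $s_0=1$, and for $k\in J_j$ set
$$
a_k=\frac{b_j}{10\Lambda_j},\qquad s_k=\frac{s_{k-1}}{100\,\ell_j\Lambda_j^2}.
$$
With $\beta(x)=\int_0^xc$, we define
$$
h(x)=x+\sum_{k\ge1}a_ks_k\,\beta(x/s_k).
$$
\end{defn}

\begin{lem}\label{member}
If $\varepsilon$ is small enough, then $h\in\WP_1$.
\end{lem}

\begin{proof}
Extend $\beta$ to $\cc$ by
$$
V(z)=\Big(\beta(x)+iy\,\beta'(x)-\tfrac12y^2\beta''(x)\Big)\,c\Big(\frac{y}{\sqrt{1+x^2}}\Big).
$$
In the strip $|x|\le2$, this function has bounded support and $\dbar V=O(y^2)$.
For $|x|\ge2$ the first factor is $\pm\beta(2)$. There the derivative of $V$ is $O(1/|x|)$, and it vanishes unless $|x|\le|y|\le2|x|$.
So $V$ is bounded and Lipschitz, and $\dbar V\in L^1(dA)$.

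Choose $\varepsilon$ so that $\varepsilon V$ has Lipschitz constant at most $\frac12$. Then
$$
F(z)=z+\sum_ka_ks_k\,V(z/s_k)
$$
is a bi-Lipschitz homeomorphism of $\cc$ which commutes with conjugation and extends $h$.
It satisfies $|\mu_F(z)|\le2\sum a_k\,|\dbar V|(z/s_k)$.
Since $dA$ is invariant under dilations and $\sum a_k\le\varepsilon$, we have $\mu_F\in L^1(dA)$.
\end{proof}

Let $P_k=[-2s_k,-s_k]$ and $N_k=[s_k,2s_k]$. These intervals are pairwise disjoint.
On $[-1,1]$ we have $h'(x)=1+\sum a_k\,c(x/s_k)$, which lies in $[1,2]$.
This function increases by $a_k$ across $P_k$ and decreases by $a_k$ across $N_k$. It is locally constant on the rest of $[-1,1]\setminus\{0\}$.
Moreover, $h$ is a translation on $[1,\infty)$ and on $(-\infty,-1]$.
The absolutely continuous measure $\nu=\nu_h$ therefore has the following properties, for some constant $C_0$.
\begin{enumerate}
\item[(a)] $\nu$ is positive on $P_k$ and negative on $N_k$, and the total variation of each of these two pieces lies between $a_k/2$ and $a_k$.
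\item[(b)] $\nu$ vanishes on the rest of $[-1,1]$.
\item[(c)] The density of $\nu$ is at most $C_0/s_k$ in absolute value on $P_k\cup N_k$, and at most $C_0$ outside $[-1,1]$.
\end{enumerate}

\begin{prop}\label{transport}
The measure $\nu$ does not lie in $\mathcal N$.
\end{prop}

\begin{proof}
Suppose that $\nu=\sum_{i=1}^m(g_i^*\lambda_i-\lambda_i)$, with $g_i\in G$ and $\lambda_i\in\mathcal M$.
If $\varphi$ is a bounded Borel function with $|\varphi\circ g_i^{-1}-\varphi|\le1$ for all $i$, then
\begin{equation}\label{bound}
\int\varphi\,d\nu=\sum_i\int(\varphi\circ g_i^{-1}-\varphi)\,d\lambda_i\le\sum_i\|\lambda_i\| .
\end{equation}
We shall contradict this by showing that short words in the $g_i$ cannot carry most of the positive mass of a block to its negative mass.

Take $j$ larger than $2m+1$ and larger than the Lipschitz constants of all the $g_i^{\pm1}$.
Write $\ell=\ell_j$ and $\Lambda=\Lambda_j$. Let $\mathcal W$ be the set of products of at most $\ell$ of the $g_i^{\pm1}$.
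It has at most $\Lambda$ elements, and each of them is $\Lambda$-bi-Lipschitz.

Step 1: We discard a few scales.
Call $k\in J_j$ \emph{bad} if, for some $w\in\mathcal W$, the distance from $w(0)$ to $0$ lies in $[s_k/\Lambda,\,4\Lambda s_k]$. Otherwise call $k$ \emph{good}.
These intervals are disjoint for distinct $k\in J_j$, so each $w$ accounts for at most one bad index.
Hence at most $\Lambda$ of the $10\Lambda$ indices in $J_j$ are bad.

Step 2: We claim that $w(P_k)\cap N_{k'}=\emptyset$ whenever $k$ and $k'$ are good and $w\in\mathcal W$.
Suppose that $p\in P_k$ and $w(p)\in N_{k'}$.
The arc $w([p,0])$ starts at $w(p)$ and runs in the positive direction. Its length lies between $s_k/\Lambda$ and $2\Lambda s_k$.
Therefore
$$
s_{k'}+s_k/\Lambda\ \le\ w(0)\ \le\ 2s_{k'}+2\Lambda s_k\ <\ 1 .
$$
With $s=\max(s_k,s_{k'})$, this gives $s/\Lambda\le w(0)\le4\Lambda s$.
So one of $k$ and $k'$ is bad, which proves the claim.

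Step 3: We choose $\varphi$.
Let $P$ be the union of the $P_k$ over the good indices $k$.
Let $\delta(x)$ be the least length of a word $w$ in the $g_i^{\pm1}$ with $x\in w(P)$, and let $\delta(x)=\infty$ if there is no such word.
Put $\varphi=\max(0,\ell-\delta)$.
This is a Borel function with $0\le\varphi\le\ell$ and $|\varphi\circ g_i^{-1}-\varphi|\le1$.
It equals $\ell$ on $P$. By Step 2 it vanishes on $N_k$ for every good $k$.

Let $k_0$ be the first index of $J_j$. Since $P\subset[-2s_{k_0},0]$, the set where $\varphi>0$ has length at most $2\Lambda^2s_{k_0}$.

Step 4: We estimate the integral in three parts.
By (a), the intervals $P_k$ and $N_k$ with $k\in J_j$ contribute at least
$$
\ell\cdot\frac{b_j}{10\Lambda}\cdot\Big(\frac{9\Lambda}2-\Lambda\Big)\ \ge\ \frac{\ell\, b_j}3\ \ge\ \frac j3 .
$$
The intervals of the later blocks contribute at least $-\ell\sum_{i>j}b_i\ge-1$.
On the rest of $S$, (b) and (c) bound the density of $\nu$ by $C_0/s_{k_0-1}$ in absolute value. So the remaining contribution is at least
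$$
-\ell\cdot2\Lambda^2s_{k_0}\cdot\frac{C_0}{s_{k_0-1}}\ \ge\ -C_0 .
$$
Hence $\int\varphi\,d\nu\ge j/3-1-C_0$. For large $j$ this contradicts \eqref{bound}.
\end{proof}

\begin{proof}[Proof of Theorem 2]
By Proposition \ref{transport}, some linear functional on $\mathcal M/\mathcal N$ is nonzero on the class of $\nu_h$.
Composing it with \eqref{hom} proves (1). Parts (2) and (3) are Proposition \ref{monolith}.
\end{proof}

By Theorem 2, the nontrivial normal subgroups of $\WP_1$ correspond bijectively to the subgroups of its abelianization.
We have not computed this abelian group. In particular, we do not know whether the kernel of \eqref{hom} is equal to $\WP_1'$.

\end{document}
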